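\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\I}{\mathcal I}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ngt}{\operatorname{neg}}
\newcommand{\bnd}{\operatorname{bnd}}
\newcommand{\ga}{\mathsf a}
\newcommand{\gb}{\mathsf b}
\newcommand{\gc}{\mathsf c}
\newcommand{\gd}{\mathsf d}

\begin{document}

\title[Poisson boundaries and flows of weights]{Poisson boundaries of finite entropy and their flows of weights}
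\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the associated flows of the non-trivial Poisson boundaries of non-degenerate random walks of finite entropy on countable groups. They are exactly the ergodic, probability preserving, loosely Bernoulli flows of zero entropy, the trivial and the periodic flows included. Every such flow already comes from a finitely supported random walk. This gives the complete list of type $III$ factors which arise, with maximal abelian diagonal, as non-commutative Poisson boundaries of these walks. The list contains the injective factor of type $III_\lambda$ for every $\lambda\in(0,1]$. It contains the injective type $III_0$ factor whose flow of weights is a horocycle flow, but not the one whose flow of weights is the Cartesian square of a horocycle flow.
\end{abstract}

\section{Introduction}

The fixed points of a normal unital completely positive map form a von Neumann algebra under the Choi--Effros product. Izumi \cite{Iz} called this algebra the non-commutative Poisson boundary of the map. In this article we determine the type $III$ factors which the construction produces from random walks of finite entropy.

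Let $G$ be a countable group and $\mu$ a probability measure on $G$ which is \emph{non-degenerate}, meaning that its support generates $G$ as a semigroup. With $\rho$ the right regular representation, put
\[
P_\mu(x)=\sum_{g\in G}\mu(g)\,\rho(g)x\rho(g)^*,\qquad x\in B(\ell^2(G)),
\]
and let $H^\infty(G,\mu)$ be the Poisson boundary of $P_\mu$. By \cite[Theorem 4.1]{Iz},
\begin{equation}\label{izumi}
H^\infty(G,\mu)\cong L^\infty(B,\nu)\rtimes G,
\end{equation}
where $(B,\nu)$ is the classical Poisson boundary. The diagonal harmonic elements correspond to $L^\infty(B,\nu)$, so they form a masa exactly when $G$ acts essentially freely on $B$. In that case $H^\infty(G,\mu)$ is an injective factor, and its flow of weights is the associated flow of the action. This flow is a complete invariant for injective type $III$ factors with separable predual \cite{Co,Kr,Ha}.

Our starting point is the work of Bhat, Bikram, De and Rakshit \cite{BBDR} on the analogous operator on the full Fock space, where $G$ is replaced by a free semigroup. Their boundary is an injective type $III$ factor with a diagonal masa. For a finite alphabet they found two restrictions: the type is never $III_0$, and type $III_\lambda$ with $0<\lambda<1$ occurs only for algebraic $\lambda$. Type $III_0$ had earlier been excluded by Izumi, Neshveyev and Okayasu \cite{INO} for finitely supported walks on non-amenable hyperbolic groups. For the Krieger types of general stationary actions, see \cite{AB}. These results lead to the following question.

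\medskip
\noindent\textbf{Question.} \emph{Which flows of weights arise from finitely supported random walks, and which from random walks of finite entropy?}
\medskip

The two classes turn out to coincide, and to be familiar from the theory of Kakutani equivalence. We call an ergodic flow \emph{standard} if it is the flow on a point, the rotation flow on a circle, or a special flow over the dyadic odometer with an integrable roof. Equivalently, it preserves a probability measure and is loosely Bernoulli of zero entropy \cite{Fe,Ka,ORW}.

\begin{mainthm}\label{A}
For an ergodic flow $Y$ on a standard measure space, the following are equivalent.
\begin{itemize}
\item[(i)] $Y$ is the associated flow of the non-trivial Poisson boundary of a non-degenerate measure of finite entropy on a countable group.
\item[(ii)] $Y$ is the associated flow of the non-trivial Poisson boundary of a non-degenerate finitely supported measure, and the action on this boundary is essentially free.
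\item[(iii)] $Y$ is standard.
\end{itemize}
\end{mainthm}

\begin{mainthm}\label{B}
Let $M$ be a type $III$ factor with separable predual. Then $M\cong H^\infty(G,\mu)$ for some non-degenerate $\mu$ of finite entropy whose diagonal harmonic elements form a masa if and only if $M$ is injective and its flow of weights is standard. When this holds, $\mu$ can be chosen finitely supported.
\end{mainthm}

Thus neither restriction found in \cite{BBDR} persists for finitely supported walks on groups. We know of no earlier example of such a walk with a boundary of type $III_0$. On the other hand there is a general restriction, which is invisible outside type $III_0$.

All our examples are images of one random walk. Let $F$ be the free group of rank four, and let $\lambda$ be the shift-invariant Markov measure on $\partial F$ specified in Section \ref{free}. A function on $\partial F$ determines a cocycle for the action of $F$, and hence a Mackey flow.

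\begin{mainthm}\label{C}
There are a non-degenerate finitely supported measure $\mu_*$ on $(\Z/6)\wr F$ and a number $h>0$ with the following property. For every real $\phi^*\in L^1(\partial F,\lambda)$ of mean $h$, there is a quotient $G$ of $(\Z/6)\wr F$ which acts essentially freely on the Poisson boundary of the image of $\mu_*$, with associated flow the Mackey flow of $\phi^*$.
\end{mainthm}

The boundary in Theorem \ref{C} is a bundle over $\partial F$, with fibres in a restricted product of fields of Laurent series. Each field adds a homomorphism to the Radon--Nikodym cocycle. The reference balls of the restricted product depend on the point of $\partial F$, so each field also adds a coboundary, and we are able to prescribe it. The sum of infinitely many coboundaries can be any function of mean zero. This last device is classical in ergodic theory, see \cite{Ko}. To identify the boundary we use Kaimanovich's entropy criterion \cite{Kai}, and we bound entropy by comparing groups which agree on large balls, as is done for diagonal products in \cite{BZ}.

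Section 2 collects preliminaries. Section 3 proves that the flow of a boundary of finite entropy is standard. Section 4 realizes every standard flow by a cocycle on $\partial F$. Section 5 builds the finite data from which the groups are made, and Section 6 identifies their boundaries and proves Theorem \ref{C}. Theorems \ref{A} and \ref{B} are deduced in Section 7.

\section{Preliminaries}

This section fixes notation, quotes two known criteria and records three elementary lemmas. The letter $A$ stands for $\Z$ or $\R$.

Let $G$ act non-singularly on $(X,\nu)$, and let $c$ be an $A$-valued cocycle, so that $c(gg',x)=c(g,x)+c(g',g^{-1}x)$. Put
\[
\I(c)=\{H\in L^\infty(X\times A): H(g^{-1}x,\tau-c(g,x))=H(x,\tau)\text{ for all }g\}.
\]
The action of $A$ on $\I(c)$ by translation in $\tau$ is the \emph{Mackey action}, or the \emph{Mackey flow} if $A=\R$. It depends only on the cohomology class of $c$. The \emph{associated flow} is the Mackey flow of $\log\frac{dg\nu}{d\nu}(x)$. Sign conventions do not matter here, because the class of standard flows is closed under time reversal.

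The \emph{edit distance} between two finite words is the least number of insertions and deletions which turn one into the other. We use the equivalence theorem of Feldman, Katok--Sataev and Ornstein--Rudolph--Weiss in the following form.

\begin{theorem}[\cite{Fe,Ka,ORW}]\label{kak}
Let $R$ be an ergodic automorphism of a non-atomic standard probability space. Suppose that, for every finite partition, the edit distance between the names of length $N$ of two independent random points is $o(N)$ in probability. Then $R$ is Kakutani equivalent to the dyadic odometer. Consequently every special flow over $R$ or $R^{-1}$ with an integrable roof is standard.
\end{theorem}

For a random walk $(g_n)$ we write $T$ for the shift on the space of increments. A measurable map $\bnd$ from this space to a $G$-space with $\bnd=g_1\cdot(\bnd\circ T)$ defines a \emph{$\mu$-boundary}. Shannon entropy is denoted by $\mathsf H$.

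\begin{theorem}[{\cite[Theorems 4.5 and 4.6]{Kai}}]\label{crit}
If $\mathsf H(\mu)<\infty$, a $\mu$-boundary is the Poisson boundary if and only if $\mathsf H(g_n\mid\bnd)=o(n)$.
\end{theorem}

In the next three lemmas $T$ is any ergodic measure preserving map, not necessarily invertible, of a probability space $(X,\Prob)$. We write $\partial f=f\circ T-f$ and $S_n\phi=\sum_{i<n}\phi\circ T^i$.

\begin{lemma}\label{cob}
\begin{itemize}
\item[(i)] If $\psi\in L^1(X;\Z)$ and $f$ is bounded and real, then $\|\psi-\partial\lfloor f+s\rfloor\|_1\le\|\psi-\partial f\|_1$ for some $s\in[0,1]$.
\item[(ii)] Every $\psi\in L^1(X;A)$ of mean zero is an $L^1$-limit of functions $\partial f$ with $f$ bounded and $A$-valued.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), apply $\int_0^1|\lfloor x+s\rfloor-\lfloor y+s\rfloor|\,ds=|x-y|$ with $x=f+\psi$ and $y=f\circ T$. For $A=\R$, part (ii) is the mean ergodic theorem. The case $A=\Z$ follows from it and (i).
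\end{proof}

\begin{lemma}\label{pos}
Let $\phi\in L^1(X;A)$ have mean $h>0$.
\begin{itemize}
\item[(i)] There is a measurable $f:X\to A$ such that $\phi+\partial f$ is non-negative and integrable, with mean $h$.
\item[(ii)] Suppose $\phi\ge0$. Let $\Theta$ be a Borel action of $A$ on $Y$, and let $\pi:X\to Y$ satisfy $\pi(Tx)=\Theta_{\phi(x)}\pi(x)$. Then the image of the measure class of $X\times A$ under $(x,\tau)\mapsto\Theta_\tau\pi(x)$ contains an invariant probability measure.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Take $f=\inf_{n\ge0}S_n\phi$. Then $f=\min(0,\phi+f\circ T)$, so $\phi+\partial f=(\phi+f\circ T)^+\le\phi^+$. The ergodic averages of $\partial f$ tend to $0$ in probability, so its mean is zero.

(ii) Define $m(u)=h^{-1}\E\int_{[0,\phi)}u(\Theta_\tau\pi)\,d\tau$ for bounded Borel $u$. For $\tau_0>0$,
\[
m(u\circ\Theta_{\tau_0})-m(u)=h^{-1}\,\E\,\partial\Big(\int_{[0,\tau_0)}u(\Theta_\tau\pi)\,d\tau\Big)=0,
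\]
so $m$ is invariant. It is clearly absolutely continuous with respect to the image class. If $m(E)=0$, then by invariance the set of $x$ with $\Theta_\tau\pi(x)\notin E$ for almost every $\tau$ contains almost all of $\{\phi>0\}$. This set is $T$-invariant, hence conull.
\end{proof}

\begin{lemma}\label{stab}
Let $\phi\in L^1(X;\Z)$ have positive mean. Then the function $\psi\mapsto\Prob(\inf_nS_n\psi<0)$ on $L^1(X;\Z)$ is upper semicontinuous at $\phi$.
\end{lemma}

\begin{proof}
Let $\epsilon>0$. By the ergodic theorem there is $\gamma>0$ such that $S_n\phi+1>\gamma n$ for all $n$, outside a set of measure $\Prob(\inf_nS_n\phi<0)+\epsilon$. By the maximal ergodic theorem $S_n|\psi-\phi|\le\gamma n$ for all $n$, outside a set of measure $\|\psi-\phi\|_1/\gamma$. Off these two sets the integers $S_n\psi$ exceed $-1$.
\end{proof}

\section{The flow of a boundary of finite entropy}

The aim of this section is the implication (i)$\Rightarrow$(iii) of Theorem \ref{A}. The point is that two orbits of the flow can be matched by putting the same long string of increments in front of two independent sample paths.

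\begin{proposition}\label{bern}
Let $(\Omega,T,\Prob)$ be a one-sided Bernoulli shift on a countable alphabet, and let $\phi\in L^1(\Omega)$ have positive mean. Let $\Theta$ be a Borel flow on a standard Borel space $Y$, and let $\pi:\Omega\to Y$ satisfy $\pi\circ T=\Theta_\phi\pi$. Give $Y$ the image of the measure class of $\Omega\times\R$ under $(\omega,\tau)\mapsto\Theta_\tau\pi(\omega)$. Then the flow $Y$ is standard.
\end{proposition}

\begin{proof}
Replacing $\phi$ by $\phi+\partial f$ and $\pi$ by $\Theta_f\pi$, we may assume $\phi\ge0$. By Lemma \ref{pos} the flow preserves a probability measure. It is ergodic, and an invariant Borel set is null exactly when its preimage under $\pi$ is null. If the flow is transitive we are done. Otherwise, by Ambrose's theorem \cite{Am}, it is a special flow over an ergodic automorphism $R$ of a non-atomic probability space $(Z,m)$, with an integrable roof bounded below by some $\epsilon_0>0$.

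Let $\zeta(\omega)\in Z$ be the base coordinate of $\pi(\omega)$. Then $\zeta\circ T=R^k\zeta$, where $k$ is an integer with $0\le k\le1+\phi/\epsilon_0$. The mean $\theta$ of $k$ is positive because $S_n\phi\to\infty$. If $\kappa$ is the law of $\zeta$, the description of invariant null sets above shows that $m$ is equivalent to $\sum_{i\in\Z}2^{-|i|}R^i\kappa$.

Fix a finite partition of $Z$. Let $u(\omega)$ be the name of $\zeta(\omega)$ at times $0,\dots,k(\omega)-1$. The concatenation
\[
U_n(\omega)=u(\omega)u(T\omega)\cdots u(T^{n-1}\omega)
\]
is the name of $\zeta(T^n\omega)$ at times $-S_nk(\omega),\dots,-1$. The function $u$ takes countably many values and has integrable length. So, given $\epsilon>0$, there is a word-valued function $u'$, depending on the first $l$ coordinates only, whose expected edit distance from $u$ is less than $\epsilon$.

Let $\omega'$ have the same first $n$ coordinates as $\omega$, and let its other coordinates be chosen independently of $\omega$. Then $u'(T^i\omega)=u'(T^i\omega')$ for $i\le n-l$. The expected edit distance between $U_n(\omega)$ and $U_n(\omega')$ is therefore at most $2\epsilon n+2l\theta$. Moreover $\E|S_nk-\theta n|=o(n)$, and the points $\zeta(T^n\omega)$, $\zeta(T^n\omega')$ are independent with law $\kappa$.

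Take $n=\lceil N/\theta\rceil$. We conclude that the names of $z$ and $z'$ at times $-N,\dots,-1$ are at distance $o(N)$ in $\kappa\times\kappa$-probability. Replacing $(z,z')$ by $(R^iz,R^{i'}z')$ changes this distance by a bounded amount. Hence the same holds in $m\times m$-probability, and Theorem \ref{kak} applies to $R^{-1}$.
\end{proof}

\begin{theorem}\label{nec}
Let $\mu$ be non-degenerate of finite entropy, with non-trivial Poisson boundary $(B,\nu)$. Then the associated flow of $B$ is standard.
\end{theorem}

\begin{proof}
Put $c(g,x)=\log\frac{dg\nu}{d\nu}(x)$ and $\phi=c(g_1,\bnd)$. Stationarity gives $\phi\le-\log\mu(g_1)$ and $\E e^{-\phi}=1$. So $\phi$ is integrable. Its mean is positive by Jensen's inequality, since $\nu$ is not invariant.

Realize the associated flow as a Borel flow $(Y,\Theta)$. By Fubini's theorem the factor map $B\times\R\to Y$ agrees almost everywhere with a map $(x,\tau)\mapsto\Theta_\tau\pi(x)$. Its invariance under $G$ says that $\pi(g^{-1}x)=\Theta_{c(g,x)}\pi(x)$. Now apply Proposition \ref{bern} to $\pi\circ\bnd$.
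\end{proof}

\section{Cocycles on the boundary of the free group}\label{free}

Here we show that every standard flow is the Mackey flow of an integrable function on $\partial F$ with a prescribed mean. We then construct certain small cocycles which are needed in Section 5.

Let $F$ be free on $\ga,\gb,\gc,\gd$. Fix a probability measure $\mu_0$ whose support consists of these four generators and their inverses. We require that $\mu_0(\gc)=\mu_0(\gc^{-1})$, and that $\mu_0(\ga)-\mu_0(\ga^{-1})$ and $\mu_0(\gb)-\mu_0(\gb^{-1})$ be rationally independent. Let $w_n$ be the random walk. Points of $\partial F$ are infinite reduced words $\xi=\xi_1\xi_2\cdots$. We write $\xi|n$ for the prefix of length $n$ and $\sigma$ for the shift.

We use the following standard facts \cite{DM,Le}. Almost surely $|w_n|/n\to\ell>0$ and $w_n$ converges to a point $\xi$. The law $\nu_0$ of $\xi$ makes $\partial F$ the Poisson boundary, and it is a Markov measure for which all reduced transitions have positive probability. The function $\phi_F(\xi)=\log\frac{d\xi_1\nu_0}{d\nu_0}(\xi)$ is positive and depends only on $\xi_1$. Let $\lambda$ be the stationary Markov measure with the same transitions. It is $\sigma$-ergodic, and $d\lambda/d\nu_0$ is bounded away from $0$ and $\infty$. Norms, means and coboundaries of functions on $\partial F$ refer to $(\sigma,\lambda)$.

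Since the Cayley graph is a tree,
\begin{equation}\label{ray}
\text{the ray from $w_n$ to $\xi$ is contained in }\{w_i:i\ge n\}.
\end{equation}
Let $k_n$ be the length of the common prefix of $w_n$ and $\xi$, and put $d_n=|w_n|-k_n$. By \eqref{ray}, $d_n=o(n)$ and $k_n/n\to\ell$ almost surely.

A function $\phi$ on $\partial F$ defines a cocycle, also written $\phi$. For a letter $s$ we set $\phi(s,\xi)=\phi(\xi)$ if $\xi_1=s$, and $\phi(s,\xi)=-\phi(s^{-1}\xi)$ otherwise. Then:
\begin{itemize}
\item $\partial f$ gives the cocycle $f(g^{-1}\xi)-f(\xi)$, and $\phi_F$ gives the Radon--Nikodym cocycle of $\nu_0$;
\item $\I(\phi)$ consists of the $H$ with $H(\sigma\xi,\tau-\phi(\xi))=H(\xi,\tau)$;
\item $\phi(w_n,\xi)$ is the $n$-th Birkhoff sum of $\phi(w_1,\xi)$ over the shift of increments, and $\E|\phi(w_1,\xi)|$ is at most a constant times $\|\phi\|_1$.
\end{itemize}
We identify a homomorphism $\chi:F\to\Z$ with the function $\chi(\xi_1)$. Its \emph{drift} is $r=\E\chi(w_1)$, and its mean is $r/\ell$. By the choice of $\mu_0$ there are homomorphisms of arbitrarily small positive drift.

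\begin{lemma}\label{block}
For every $\theta>0$ and each $A\in\{\Z,\R\}$ there is $\psi\in L^1(\partial F;A)$ of mean $\theta$ whose Mackey action is trivial. If an integer-valued $\psi$ has this property and $a>0$, then the Mackey flow of $a\psi$ is $\R/a\Z$.
\end{lemma}

\begin{proof}
Cut a word beginning with $\ga$ into blocks, starting a new block at each occurrence of $\ga$. Given $\xi_1=\ga$, the blocks $u_1,u_2,\dots$ are independent, with a common law of countably infinite support. Let $\psi(\xi)=N(u_1)$ if $\xi_1=\ga$, and $\psi(\xi)=0$ otherwise, where $N\ge0$ is an $A$-valued function of a block.

Let $H\in\I(\psi)$. The function $\bar H(\tau)=\E(H(\xi,\tau)\mid\xi_1=\ga)$ is bounded and harmonic for the random walk on $A$ with steps $-N(u_i)$. By the Choquet--Deny theorem it is invariant under the values of $N$. So the conditional expectation of $H(\cdot,\tau)$ given $u_1,\dots,u_n$ is $\bar H(\tau)$, and $H=\bar H$. Thus the Mackey action is trivial if the values of $N$ generate a dense subgroup of $A$.

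There are blocks of arbitrarily small probability. Give one such block the value $1$ and, if $A=\R$, another the value $\sqrt2$. Choose the remaining values greedily so that the mean is $\theta$. For the last assertion, an element of $\I(a\psi)$ restricts to an element of $\I(\psi)$ on almost every coset of $a\Z$.
\end{proof}

\begin{proposition}\label{flow}
For every standard flow $Y$ and every $h>0$ there is $\phi^*\in L^1(\partial F)$ of mean $h$ whose Mackey flow is $Y$.
\end{proposition}

\begin{proof}
Lemma \ref{block} covers the point and the circles. So let $Y$ be the special flow over $z\mapsto z+1$ on the dyadic integers $\Z_2$, with integrable roof $\varrho>0$. Put $\theta=h/\int\varrho$.

\emph{Step 1: the odometer.} By Lemma \ref{block}, choose integer-valued $\psi_j$, $j\ge0$, of mean $2^{-j}\theta$ and with trivial Mackey action. For bounded integer-valued $\beta_j$, to be chosen, put
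\[
\pi_j=\sum_{i<j}2^i\beta_i,\qquad \phi^{(j)}=2^j\psi_j+\partial\pi_j .
\]
Then $\I(\phi^{(j)})$ consists of the functions of $k+\pi_j(\xi)\bmod 2^j$, where $(\xi,k)\in\partial F\times\Z$. We have
\[
\phi^{(j+1)}-\phi^{(j)}=2^j(2\psi_{j+1}-\psi_j+\partial\beta_j).
\]
By Lemma \ref{cob}, $\beta_j$ can be chosen to make this as small in $L^1$ as we like.

For $u\in L^1(\partial F\times\Z)$ let $N_\phi(u)=\sup|\int uH|$, taken over the unit ball of $\I(\phi)$. The skew product defined by $\phi$ gives an isometric action of $F$ on $L^1(\partial F\times\Z)$. By the Hahn--Banach theorem, $N_\phi(u)$ is the distance from $u$ to the span of the elements $gu'-u'$. For fixed $g$ and $u'$, the element $gu'$ depends continuously on $\phi\in L^1(\partial F;\Z)$. So $N_\phi(u)$ is upper semicontinuous in $\phi$.

Fix a dense sequence $(u_i)$ in $L^1(\partial F\times\Z)$. Choosing the $\beta_j$ in turn, we arrange that $\sum_j\|\phi^{(j+1)}-\phi^{(j)}\|_1<\infty$ and that the limit $\phi$ satisfies
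\begin{equation}\label{usc}
N_\phi(u_i)\le N_{\phi^{(j)}}(u_i)+1/j\qquad(1\le i\le j).
\end{equation}
The mean of $\phi$ is $\theta$. With $\pi=\sum_i2^i\beta_i\in\Z_2$ we have $\pi\circ\sigma=\pi+\phi$. Let $\mathcal A$ be the von Neumann algebra of functions of $k+\pi(\xi)$. Then $\I(\phi^{(j)})\subseteq\mathcal A\subseteq\I(\phi)$ for all $j$. By \eqref{usc}, $\mathcal A$ and $\I(\phi)$ induce the same seminorm on $L^1$, so they are equal.

By Lemma \ref{pos}(i) we may replace $\phi$ and $\pi$ by $\phi+\partial f$ and $\pi+f$, and assume $\phi\ge0$. The invariant measure constructed in Lemma \ref{pos}(ii) must be Haar measure on $\Z_2$. So $\I(\phi)=L^\infty(\Z_2)$, and
\begin{equation}\label{haar}
\int\sum_{0\le i<\phi(\xi)}\varrho(\pi(\xi)+i)\,d\lambda(\xi)=\theta\int\varrho=h.
\end{equation}

\emph{Step 2: the roof.} Let $\varrho_k$, $k\in\Z$, be the Birkhoff cocycle of $\varrho$ over the odometer. Put $\phi^*(\xi)=\varrho_{\phi(\xi)}(\pi(\xi))$. This is non-negative, and it has mean $h$ by \eqref{haar}. We identify $L^\infty(Y)$ with the functions $\bar H$ on $\Z_2\times\R$ satisfying $\bar H(z+1,\tau-\varrho(z))=\bar H(z,\tau)$. For such $\bar H$, the function $\bar H(\pi(\xi),\tau)$ lies in $\I(\phi^*)$.

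Conversely, let $H\in\I(\phi^*)$. For almost every $\tau$ the function
\[
(\xi,k)\mapsto H\big(\xi,\tau+\varrho_k(\pi(\xi))\big)
\]
lies in $\I(\phi)$, so it has the form $\bar H(k+\pi(\xi),\tau)$. Comparing $k$ with $k+1$ gives $\bar H\in L^\infty(Y)$. Taking $k=0$ gives $H(\xi,\tau)=\bar H(\pi(\xi),\tau)$.
\end{proof}

For integer-valued $\psi$ put
\[
\ngt(\psi)=\Prob\Big(\inf_{n\ge0}\psi(w_n,\xi)<0\Big).
\]

\begin{lemma}\label{small}
For every $\epsilon>0$ there are a homomorphism $\chi$ of positive drift and $f\in L^1(\partial F;\Z)$ such that $\psi=\chi+\partial f$ is non-negative, $\|\psi\|_1<\epsilon$ and $\ngt(\psi)<\epsilon$.
\end{lemma}

\begin{proof}
Choose an integer $C\ge0$ with $\Prob(\inf_n(k_n-d_n)<-C)<\epsilon/3$. For $\chi$ of drift $r>0$ put $m_i(\xi)=\min_{i'\ge i}\chi(\xi|i')$. These functions are integrable. Indeed, by \eqref{ray}, $m_0\ge\min_n\chi(w_n)$, and $\chi(w_n)$ is a random walk with bounded steps and positive drift. We have
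\[
0\le m_{i+1}-m_i=\chi+\partial m_i,
\]
and this function has mean $r/\ell$. Choose $\chi$ with $r$ so small that $r/\ell<\epsilon$ and $\nu_0(m_{D-C}\ne m_D)<\epsilon/3$ for every $D\ge C$. We take $f=m_D$, with $D$ large.

The number $\psi(w_n,\xi)+f(\xi)=\chi(w_n)+f(w_n^{-1}\xi)$ is the minimum of $\chi$ over the vertices at distance at least $D$ from $w_n$ on the ray from $w_n$ to $\xi$. If $d_n\le D$ it equals $m_{D+k_n-d_n}(\xi)$. Outside an event of probability $2\epsilon/3$, it is therefore at least $f(\xi)$ for all such $n$.

Let $a$ be the maximum of $|\chi|$ on the letters. Almost surely $\min_{i\ge n}\chi(w_i)\ge ad_n$ for all large $n$. For large $D$ this holds for all $n>D$, outside an event of probability less than $\epsilon/3$. If $d_n>D$ then $n>D$, and by \eqref{ray} the minimum above is at least $aD\ge f(\xi)$.
\end{proof}

\section{Registers and markers}

This section produces the data from which the groups are built. The main result is Proposition \ref{data}. We write $\val$ for the $t$-adic valuation on $\F_p((t))$.

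Let $p$ be a prime and $\chi$ a homomorphism of positive drift. A \emph{register} over $(p,\chi)$ consists of a finite quotient $x\mapsto\bar x$ of $F$ onto a group $Q$, and a map
\[
\kappa:Q\times\{\ga,\gb,\gc,\gd\}\to\F_p[t^{\pm1}].
\]
Its \emph{output} is
\[
\Phi(\xi)=\sum\pm\,t^{\chi(x)}\kappa(\bar x,s)\in\F_p((t)).
\]
The sum runs over the edges $(x,xs)$, $s\in\{\ga,\gb,\gc,\gd\}$, of the ray from the identity to $\xi$. The sign is $+$ if the ray passes from $x$ to $xs$, and $-$ otherwise. The series converges whenever $\chi(\xi|n)\to\infty$, hence almost everywhere.

\begin{lemma}\label{reg}
Let $f\in L^1(\partial F;\Z)$, let $u\ge f$ be measurable and integer-valued, and let $\epsilon>0$. There is a register over $(p,\chi)$ with
\[
\lambda(\val\Phi\ne u)<\epsilon,\qquad\|(f-\val\Phi)^+\|_1<\epsilon .
\]
\end{lemma}

\begin{proof}
Replacing $u$ by $\min(u,f+N)$ with $N$ large, we may assume that $u$ is integrable. Choose an integer-valued $u'$, depending only on $\xi|l$ for some $l\ge1$, with $\|u-u'\|_1<\epsilon/2$. For $L>l$, choose a finite quotient $Q$ in which the ball of radius $L$ embeds.

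If $(x,xs)$ is the last edge of a reduced word $y$ of length $l$, put $\kappa(\bar x,s)=\pm t^{u'(y)-\chi(x)}$, with the sign which this edge carries in the definition of $\Phi$. Let $\kappa$ vanish elsewhere. The first $L$ edges of the ray to $\xi$ contribute exactly $t^{u'(\xi)}$. The other edges contribute a series of valuation at least
\[
J_L(\xi)=\min_{i\ge L}\chi(\xi|i)-C,
\]
where $C$ does not depend on $L$. So $\val\Phi=u'$ where $J_L>u'$, and everywhere
\[
(f-\val\Phi)^+\le|u-u'|+(f-J_L)^+.
\]
The functions $J_L$ are integrable and increase to $\infty$. Any large $L$ will do.
\end{proof}

For $m\ge1$, call $n\ge m+2$ an \emph{$m$-marker} of $\xi$ if
\[
\xi_{n-m}\cdots\xi_{n+m}=\gc^m\gd\,\gc^{-m}.
\]
Two $m$-markers differ by at least $2m+1\geq m+2$. So if $n$ is an $m$-marker of $\xi$, the later ones are exactly the numbers $n+n'$ with $n'$ an $m$-marker of $\sigma^n\xi$.

A \emph{request system} assigns, measurably, a finite set $\mathcal R(\xi)\subset\Z$ to each $\xi$. Its \emph{intensity} is $\int|\mathcal R|\,d\lambda$. Given $\chi$, the \emph{requests at time $n\ge0$} are the elements of $\chi(\xi|n)+\mathcal R(\sigma^n\xi)$.

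We match requests to $m$-markers as follows. For $n=0,1,2,\dots$ in turn, write an opening bracket if $n$ is an $m$-marker, and then one closing bracket for each request at time $n$, in increasing order. Pair the brackets in the usual way. A request is then either unmatched or matched to a marker which is not later than it. Note that
\begin{equation}\label{partner}
\begin{gathered}
\text{if the marker $n$ is matched, its partner is the request for $\chi(\xi|n)+x$,}\\
\text{where $x$ is the first unmatched request of $\sigma^n\xi$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{match}
For every $m$ there is $\eta_m>0$ with the following property. For a request system of intensity less than $\eta_m$, almost surely only finitely many requests are unmatched by $m$-markers, and outside a set of $\lambda$-measure $2^{-m}$ there is no unmatched request.
\end{lemma}

\begin{proof}
Let $N_n$ be the number of $m$-markers in $[0,n]$. The number of unmatched requests is $\sup_n(S_{n+1}|\mathcal R|-N_n)^+$. The ratio $N_n/n$ tends almost surely to a positive constant. Choose $\gamma>0$ below this constant such that $N_n+1>\gamma(n+1)$ for all $n$, outside a set of measure $2^{-m-1}$. Put $\eta_m=2^{-m-1}\gamma$. The two assertions follow from the ergodic theorem and the maximal ergodic theorem.
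\end{proof}

Partition the positive integers into infinite sets $I_1,I_2,\dots$. Put $p_j=2$ for even $j$ and $p_j=3$ for odd $j$.

\begin{proposition}\label{data}
There is $h>0$ with the following property. For every real $\phi^*\in L^1(\partial F)$ of mean $h$, one can find, for each $j\ge1$, a homomorphism $\chi_j$ of drift $r_j>0$, functions $f_j,f_j^-\in L^1(\partial F;\Z)$, and registers over $(p_j,\chi_j)$ with outputs $\Phi_m$, $m\in I_j$, such that the following hold.
\begin{itemize}
\item[(a)] The functions $\psi_j=\chi_j+\partial f_j$ satisfy $\sum_j\|\psi_j\|_1<\infty$, and
\[
\phi=\phi_F+\sum_j\psi_j\log p_j
\]
is cohomologous to $\phi^*$.
\item[(b)] $\val\Phi_m\ge f_j^-$ for all $m\in I_j$. Almost surely, for all large $j$,
\[
\inf_{n\ge0}\big(\chi_j(w_n)+f_j^-(w_n^{-1}\xi)\big)=f_j(\xi).
\]
\item[(c)] For almost every $\xi$, the set
\[
\{\chi_j(\xi|n)+\val\Phi_m(\sigma^n\xi):\ m\in I_j,\ n\text{ an $m$-marker of }\xi\}
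\]
contains all large integers for every $j$, and contains all integers $\ge f_j(\xi)$ for all large $j$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the number $h$.} By Lemma \ref{small}, choose $\chi_j$ and $f_j^0$ such that $\psi_j^0=\chi_j+\partial f_j^0\ge0$ satisfies
\begin{equation}\label{open}
\|\psi\|_1<\min(2^{-j},\eta_{\min I_j}),\qquad\ngt(\psi)<2^{-j}.
\end{equation}
By Lemma \ref{stab}, applied to the shift of increments, there is $0<\delta_j<2^{-j}$ such that \eqref{open} holds for every integer-valued $\psi$ within $2\delta_j$ of $\psi_j^0$ in $L^1$. Let $h>0$ be the mean of $\phi^0=\phi_F+\sum_j\psi_j^0\log p_j$.

\emph{Step 2: the functions $f_j$.} For $i\ge1$ choose integers $a_i,b_i$ with
\[
0<\gamma_i:=a_i\log2+b_i\log3<2^{-i}.
\]
The function $\phi^*-\phi^0$ has mean zero. By Lemma \ref{cob}(ii) and telescoping, it is the sum of an absolutely convergent series $\sum_{i\ge0}\partial\beta_i$ in $L^1$, with each $\beta_i$ bounded and with $\|\partial\beta_i\|_1$ as small as we wish for $i\ge1$. By Lemma \ref{cob}(i) there are bounded integer-valued $n_i$ with
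\[
|\beta_i-\gamma_in_i|\le\gamma_i,\qquad\|\partial n_i\|_1\le\|\partial\beta_i\|_1/\gamma_i .
\]
Put $f_{2i}=f_{2i}^0+a_in_i$ and $f_{2i-1}=f_{2i-1}^0+b_in_i$. If the $\|\partial\beta_i\|_1$ are small enough, then $\|\psi_j-\psi_j^0\|_1<\delta_j$ for all $j$. Moreover
\[
\phi^*-\phi=\partial\Big(\beta_0+\sum_{i\ge1}(\beta_i-\gamma_in_i)\Big),
\]
and the series converges uniformly. This proves (a).

\emph{Step 3: the registers.} Fix $j$, and write $m'$ for the successor of $m$ in $I_j$. By induction on $m\in I_j$ we define a register and a request system $\mathcal R_m$ of intensity less than $\eta_m$. For $m=\min I_j$ let
\[
\mathcal R_m(\xi)=\Z\cap\big[f_j(\xi),\ \chi_j(\xi_1)+f_j(\sigma\xi)\big).
\]
Its intensity is $\|\psi_j^+\|_1<\eta_m$, by \eqref{open}.

Given $\mathcal R_m$, match its requests to $m$-markers. Put $u_m(\xi)=\max(x,f_j(\xi))$, where $x$ is the first unmatched request of $\xi$. If there is none, put $u_m(\xi)=f_j(\xi)$. By Lemma \ref{reg} there is a register with
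\[
\lambda(\val\Phi_m\ne u_m)<\min(2^{-m},\eta_{m'}),\qquad\|(f_j-\val\Phi_m)^+\|_1<2^{-m-1}\delta_j .
\]
Let $\mathcal R_{m'}(\xi)=\{u_m(\xi)\}$ if $\val\Phi_m(\xi)\ne u_m(\xi)$, and let it be empty otherwise. Its intensity is less than $\eta_{m'}$.

Put $f_j^-=f_j-\sum_{m\in I_j}(f_j-\val\Phi_m)^+$. Then $\val\Phi_m\ge f_j^-$ and $\|f_j-f_j^-\|_1<\delta_j/2$. So $\chi_j+\partial f_j^-$ satisfies \eqref{open}, and $\lambda(f_j^-\ne f_j)<2^{-j}$. The Borel--Cantelli lemma gives (b).

\emph{Step 4: proof of} (c). By Lemma \ref{match} and the Borel--Cantelli lemma, almost every $\xi$ has two properties. First, the total number of unmatched requests, over all the systems $\mathcal R_m$, is finite. Second, for each $n$ we have $\val\Phi_m(\sigma^n\xi)=u_m(\sigma^n\xi)$ for all large $m$.

Fix $j$ and put $y_n=\chi_j(\xi|n)+f_j(\sigma^n\xi)$, which tends to $\infty$. Let $x\ge f_j(\xi)=y_0$, and suppose that no request for $x$ in the systems $\mathcal R_m$, $m\in I_j$, is unmatched. It suffices to show that $x$ lies in the set in (c).

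Let $n_0$ be the first time with $y_{n_0+1}>x$. Then the first system requests $x$ at time $n_0$, and $y_n\le x$ for all $n\le n_0$. Suppose that $\mathcal R_m$ requests $x$ at some time $\le n_0$. This request is matched to an $m$-marker $n\le n_0$. By \eqref{partner} and $y_n\le x$,
\[
\chi_j(\xi|n)+u_m(\sigma^n\xi)=x .
\]
If $\val\Phi_m(\sigma^n\xi)=u_m(\sigma^n\xi)$ we are done. If not, $\mathcal R_{m'}$ requests $x$ at time $n$, and we repeat the argument. The process stops by the second property, since all the times involved are at most $n_0$.
\end{proof}

\section{The groups and their Poisson boundaries}

Fix $\phi^*$ and the data of Proposition \ref{data}. We define a group, exhibit a $\mu$-boundary and compute its associated flow. We then show that this is the whole Poisson boundary and that the action is free.

For $m\in I_j$ let $(Q_m,\kappa_m)$ be the $m$-th register. Let $E_m=\F_{p_j}[Q_m]$, with basis $[q]$, and put $e_m=[1]\in E_m$. Let $\Lambda_m$ be a copy of $\F_{p_j}[t^{\pm1}]$. Let $L$ be the free $\Z/6$-module with basis $\varepsilon_i$, $i\in\Z$. Put
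\[
\widetilde V=L\oplus\bigoplus_{m\ge1}(E_m\oplus\Lambda_m).
\]
We let a generator $s\in\{\ga,\gb,\gc,\gd\}$ act on the right by
\begin{align*}
y\cdot s&=t^{-\chi_j(s)}y &&(y\in\Lambda_m,\ m\in I_j),\\
[q]\cdot s&=[q\bar s]+t^{-\chi_j(s)}\kappa_m(q,s)\in E_m\oplus\Lambda_m&&(q\in Q_m,\ m\in I_j),
\end{align*}
and by
\[
\varepsilon_i\cdot\ga=\varepsilon_i\cdot\gb=\varepsilon_i,\qquad\varepsilon_i\cdot\gc=\varepsilon_{i+1},\qquad\varepsilon_i\cdot\gd=\varepsilon_i+e_i,
\]
where $e_i=0$ for $i\le0$. These maps are block triangular with invertible diagonal blocks, so they define a right action of $F$.

Let $V$ be the submodule generated by $\varepsilon_0$. The group $F\ltimes V$, with product $(g,v)(g',v')=(gg',v\cdot g'+v')$, is a quotient of $(\Z/6)\wr F$. Let $\mu_*$ be the law on $(\Z/6)\wr F$ of a $\mu_0$-step followed by the addition of a uniformly distributed element of $\Z/6$ to the lamp at the current position. It is non-degenerate, and it has $48$ atoms. Its image drives the random walk
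\[
(w_n,x_n),\qquad x_n=\sum_{i=1}^nz_i\,\varepsilon_0\cdot w_i^{-1}w_n,
\]
where the $z_i$ are independent, uniform in $\Z/6$, and independent of $(w_n)$.

\subsection*{The boundary map}
Put $K_j=\F_{p_j}((t))$ and $O_j=\F_{p_j}[[t]]$. We write $t^{\chi(g)}$ for the automorphism of $\prod_jK_j$ which multiplies the $j$-th coordinate by $t^{\chi_j(g)}$. We restrict $\xi$ to the invariant conull set on which, for every $j$, both $\chi_j(\xi|n)$ and $\chi_j(\xi|n)+f_j^-(\sigma^n\xi)$ tend to $\infty$.

Let $v^{(m)}$ be the $\Lambda_m$-component of $v\in\widetilde V$, where $m\in I_j$. There is a constant $C_m$ such that, for all $v$, all $g$ and every letter $s$,
\begin{equation}\label{step}
\begin{gathered}
t^{\chi_j(gs)}(v\cdot gs)^{(m)}-t^{\chi_j(g)}(v\cdot g)^{(m)}\\
\text{has all its degrees within $C_m$ of $\chi_j(g)$.}
\end{gathered}
\end{equation}
So the limit
\[
\pi^{(m)}_\xi(v)=\lim_{n\to\infty}t^{\chi_j(\xi|n)}(v\cdot\xi|n)^{(m)}\in K_j
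\]
exists. It satisfies $\pi^{(m)}_{g\xi}(v)=t^{\chi_j(g)}\pi^{(m)}_\xi(v\cdot g)$. It is the identity on $\Lambda_m$, it vanishes on $E_{m'}\oplus\Lambda_{m'}$ for $m'\ne m$, and $\pi^{(m)}_\xi(e_m)=\Phi_m(\xi)$.

Let $\gamma(x)$ be the exponent sum of $\gc$ in $x$. Following $\varepsilon_i$ along the ray to $\xi$, we see that $\pm e_m$ is added at the vertex $x\gd$ whenever the ray crosses an edge $(x,x\gd)$ with $i+\gamma(x)=m$. Therefore
\begin{equation}\label{tap}
\pi_\xi^{(m)}(\varepsilon_i)=\sum\pm\,t^{\chi_j(x\gd)}\,\Phi_m\big((x\gd)^{-1}\xi\big),
\end{equation}
the sum running over those edges. Since $\val\Phi_m\ge f_j^-$, and each edge occurs for at most one $m$, the series $\sum_{m\in I_j}\pi^{(m)}_\xi(v)$ converges in $K_j$ for every $v$. We take it as the $j$-th coordinate of a homomorphism $\pi_\xi:\widetilde V\to\prod_jK_j$. Then
\begin{equation}\label{equiv}
\pi_{g\xi}(v)=t^{\chi(g)}\pi_\xi(v\cdot g).
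\end{equation}

The set $N=\{v\in V:\pi_\xi(v)=0\text{ for almost every }\xi\}$ is a submodule. We define
\[
G=F\ltimes(V/N),
\]
and we let $\mu$ be the image of $\mu_*$. By \eqref{equiv}, $G$ acts on $\partial F\times\prod_jK_j$, modulo a null set of $\xi$, by
\[
(g,v)(\xi,y)=\big(g\xi,\ t^{\chi(g)}(y+\pi_\xi(v))\big).
\]

Now let $\xi=\lim w_n$. For $x\in F$ put $\langle x,v\rangle=t^{\chi(x)}\pi_{x^{-1}\xi}(v)$, so that $\langle x,v\rangle=\langle xg,v\cdot g\rangle$. By \eqref{tap} and \eqref{ray}, the $j$-th coordinate of $\langle w_n,\varepsilon_0\rangle$ has valuation at least
\begin{equation}\label{lower}
M_{j,n}:=\inf_{i\ge n}\big(\chi_j(w_i)+f_j^-(w_i^{-1}\xi)\big).
\end{equation}
The sequence $f_j^-(w_i^{-1}\xi)$ is stationary and integrable, so $M_{j,n}=r_jn+o(n)$ almost surely. Hence
\[
y=\sum_{n\ge1}z_n\langle w_n,\varepsilon_0\rangle=\lim_{n\to\infty}\langle w_n,x_n\rangle
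\]
exists in the product topology. The map $\bnd=(\xi,y)$ satisfies $\bnd=(w_1,x_1)\cdot(\bnd\circ T)$. It defines a $\mu$-boundary $(B,\nu)$.

\begin{proposition}\label{rn}
The associated flow of $(B,\nu)$ is the Mackey flow of $\phi^*$.
\end{proposition}

\begin{proof}
Given the path $(w_n)$, the law of $y$ is the image of Haar measure on $(\Z/6)^{\mathbb N}$ under a continuous homomorphism. So it is Haar measure on the compact group $W$ generated by the $\langle w_n,\varepsilon_0\rangle$, $n\ge1$. By \eqref{lower}, $W\subseteq\prod_jt^{M_{j,0}}O_j$. By Proposition \ref{data}(b), $M_{j,0}=f_j(\xi)$ for all large $j$.

For a lower bound on $W$, let $m\in I_j$, let $n$ be an $m$-marker of $\xi$, and put $x=\xi|n$. Since $e_m=\varepsilon_0\cdot\gc^m\gd-\varepsilon_0\cdot\gc^m$,
\[
\langle x,e_m\rangle=\langle x(\gc^m\gd)^{-1},\varepsilon_0\rangle-\langle x\gc^{-m},\varepsilon_0\rangle .
\]
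The two vertices on the right are $\xi|(n-m-1)$ and $\xi|(n+m)$. The walk visits both at positive times, so $\langle x,e_m\rangle\in W$. This element has $j$-th coordinate $t^{\chi_j(\xi|n)}\Phi_m(\sigma^n\xi)$, and its other coordinates vanish. A closed subgroup of $K_j$ which has elements of every valuation $\ge M$ contains $t^MO_j$. So Proposition \ref{data}(c) gives
\[
W\supseteq\prod_jt^{M_j'}O_j,\qquad\text{with $M'_j=f_j(\xi)$ for all large $j$.}
\]

Let $\mathbb K_\xi$ be the restricted product of the $K_j$ with respect to the subgroups $t^{f_j(\xi)}O_j$. Let $m_\xi$ be the Haar measure on $\mathbb K_\xi$ which gives mass one to $\prod_jt^{f_j(\xi)}O_j$. We have shown that $W$ is almost surely a compact open subgroup of $\mathbb K_\xi$. Hence $\nu$ is absolutely continuous with respect to $\mathfrak m=\int m_\xi\,d\nu_0(\xi)$.

By Proposition \ref{data}(a), for each $g$ and almost every $\xi$ only finitely many of the integers
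\[
\psi_j(g,\xi)=\chi_j(g)+f_j(g^{-1}\xi)-f_j(\xi)
\]
are non-zero. So $t^{\chi(g)}$ maps $\mathbb K_{g^{-1}\xi}$ onto $\mathbb K_\xi$, and it carries $m_{g^{-1}\xi}$ to $\prod_jp_j^{\psi_j(g,\xi)}\,m_\xi$. Also $\pi_\xi(\varepsilon_0)\in\mathbb K_\xi$, by \eqref{lower} with $n=0$. Hence $\pi_\xi(V)\subseteq\mathbb K_\xi$, by \eqref{equiv}. Translations preserve $m_\xi$, so
\[
\log\frac{d\,(g,v)\mathfrak m}{d\mathfrak m}(\xi,y)=\phi_F(g,\xi)+\sum_j\psi_j(g,\xi)\log p_j=\phi(g,\xi).
\]
Since $\mu$ is non-degenerate, $\nu$ is quasi-invariant. It is thus equivalent to the restriction of $\mathfrak m$ to an invariant set, and its Radon--Nikodym cocycle is cohomologous to $\phi(g,\xi)$.

Finally, let $\mathbb L_\xi$ be the closure of $\pi_\xi(V)$ in $\mathbb K_\xi$. It contains $W$, so it is open and it carries the conditional measure of $\nu$ over $\xi$. The group $V$ acts on $\mathbb L_\xi$ by a dense group of translations, hence ergodically, and the cocycle vanishes on $V$. So the invariant functions on $B\times\R$ do not depend on $y$. They form the algebra $\I(\phi)$, and $\phi$ is cohomologous to $\phi^*$.
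\end{proof}

\begin{proposition}\label{max}
$(B,\nu)$ is the Poisson boundary of $(G,\mu)$.
\end{proposition}

\begin{proof}
We verify the condition of Theorem \ref{crit}. Fix $M\ge1$. Let $x_n'$ be $x_n$ with its components in $\Lambda_1,\dots,\Lambda_M$ deleted, and put
\[
y_{j,n}=t^{\chi_j(w_n)}\sum_{m\in I_j,\ m\le M}x_n^{(m)}.
\]
Only finitely many $j$ contribute. The position $g_n\in G$ is determined by $w_n$, $x_n'$ and the $y_{j,n}$, because these determine $\pi_\eta(x_n)$ for every $\eta$. We estimate the three parts in turn.

First, $\mathsf H(w_n\mid\xi)=o(n)$, since $\partial F$ is the Poisson boundary of $(F,\mu_0)$.

Second, let $\tau_n$ be the image of $(w_n,x_n)$ modulo the submodule $\bigoplus_{m\le M}(E_m\oplus\Lambda_m)$. It is a random walk, and it determines $x_n'$ up to a component in the finite set $E_1\oplus\dots\oplus E_M$. In $M$ steps no $\varepsilon_m$ with $m>M$ is reached. So $\tau_M$ is determined by $w_M$ and the $L$-component of $x_M$. That component is supported in a random interval of expected length $O(\sqrt M)$, because $\gamma(w_n)$ has zero drift. Hence $\mathsf H(\tau_M)\le\mathsf H(w_M)+O(\sqrt M)$, with an absolute constant. Let $h_F=\lim\mathsf H(w_n)/n$. By subadditivity,
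\[
\limsup_n\frac{\mathsf H(x_n'\mid w_n)}n\le\lim_n\frac{\mathsf H(\tau_n)-\mathsf H(w_n)}n\le\frac{\mathsf H(\tau_M)}M-h_F=:\epsilon_M,
\]
and $\epsilon_M\to0$ as $M\to\infty$.

Third, the $j$-th coordinate of $y-\langle w_n,x_n\rangle$ has valuation at least $M_{j,n}=r_jn+o(n)$. The $j$-th coordinate of $\langle w_n,x_n\rangle-\langle w_n,x_n'\rangle$ is $y_{j,n}$. By \eqref{step}, $y_{j,n}$ has no terms of degree above $\max_{i\le n}\chi_j(w_i)+O(1)=r_jn+o(n)$. So for every $\epsilon>0$, with probability tending to one, the data $(\xi,y,w_n,x_n')$ determine all coefficients of $y_{j,n}$ outside the degrees in $[(r_j-\epsilon)n,(r_j+\epsilon)n]$. In any case $y_{j,n}$ takes at most $48^n$ values. It follows that
\[
\mathsf H(y_{j,n}\mid\xi,y,w_n,x_n')=o(n).
\]

Adding the three estimates gives $\limsup_n\mathsf H(g_n\mid\bnd)/n\le\epsilon_M$. Now let $M\to\infty$.
\end{proof}

\begin{proposition}\label{freeact}
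The action of $G$ on $(B,\nu)$ is essentially free.
\end{proposition}

\begin{proof}
A non-trivial element of $F$ fixes only two points of $\partial F$, and $\nu_0$ has no atoms. So it suffices to show that $Z(v)=\{\xi:\pi_\xi(v)=0\}$ is null or conull for every $v\in\widetilde V$. Consider the submodules
\[
V_1=\bigoplus_m\Lambda_m\ \subset\ V_2=\bigoplus_m(E_m\oplus\Lambda_m)\ \subset\ V_3=\widetilde V.
\]
The assertion holds on $V_1$, where $\pi_\xi$ does not depend on $\xi$. Suppose it holds on $V_{i-1}$, and let $v\in V_i$ with $\nu_0(Z(v))>0$.

By \eqref{equiv} and martingale convergence,
\[
\nu_0(Z(v\cdot w_n))=(w_n\nu_0)(Z(v))\to1
\]
with positive probability. Moreover, the class of $v\cdot w_n$ modulo $V_{i-1}$ almost surely takes some value infinitely often. For $i=2$ this is because the orbit of the class is finite, and for $i=3$ because $\gamma(w_n)$ is recurrent.

We obtain translates $v_1,v_2,\dots$ of $v$, all congruent modulo $V_{i-1}$, with $\nu_0(Z(v_k))>1/2$ and $\nu_0(Z(v_k))\to1$. The set $Z(v_k-v_1)$ contains $Z(v_k)\cap Z(v_1)$, which has positive measure. By hypothesis $Z(v_k-v_1)$ is conull, so $Z(v_k)=Z(v_1)$ up to a null set. Hence $Z(v_1)$ is conull, and so is its translate $Z(v)$.
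\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Neither $\mu_*$ nor the number $h$ of Proposition \ref{data} depends on $\phi^*$. The theorem follows from Propositions \ref{rn}, \ref{max} and \ref{freeact}.
\end{proof}

\section{Type classification}

We can now prove the first two theorems of the introduction and list some consequences.

\begin{proof}[Proof of Theorem \ref{A}]
The implication (ii)$\Rightarrow$(i) is trivial, and (i)$\Rightarrow$(iii) is Theorem \ref{nec}. For (iii)$\Rightarrow$(ii), take $h$ from Theorem \ref{C}, choose $\phi^*$ by Proposition \ref{flow}, and apply Theorem \ref{C}. The resulting boundary is non-trivial, since it maps onto $\partial F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that $M\cong H^\infty(G,\mu)$ as in the statement. It is injective, being the range of a unital completely positive projection on $B(\ell^2(G))$. By \eqref{izumi} the action on $B$ is essentially free, and $B$ is non-trivial because $M$ is of type $III$. So the flow of weights of $M$ is standard, by Theorem \ref{nec}.

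Conversely, let $M$ be injective with standard flow of weights $Y$. Theorem \ref{A} gives a finitely supported $\mu$ for which $H^\infty(G,\mu)$ is an injective factor with a diagonal masa and with flow of weights $Y$. This factor is of type $III$, because $Y$ preserves a probability measure and so is not the translation flow on $\R$. It is isomorphic to $M$ by the classification of injective factors \cite{Co,Kr,Ha}.
\end{proof}

\begin{coro}
The following injective factors are non-commutative Poisson boundaries of non-degenerate finitely supported random walks:
\begin{itemize}
\item[(i)] the factor of type $III_\lambda$, for every $0<\lambda\le1$;
\item[(ii)] the factors of type $III_0$ whose flow of weights is a minimal linear flow on the two-torus, or the horocycle flow of a compact hyperbolic surface.
\end{itemize}
On the other hand, a type $III$ factor does not occur as in Theorem \ref{B} if its flow of weights has no equivalent invariant probability measure, or has positive entropy, or is the Cartesian square of such a horocycle flow.
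\end{coro}

\begin{proof}
The flows in (i) are the circles and the point. Linear flows on the torus are standard \cite{Ka}, and so are horocycle flows \cite{Ra1}. A standard flow preserves a probability measure and has zero entropy. The Cartesian square of a horocycle flow is not loosely Bernoulli \cite{Ra2}.
\end{proof}

\begin{remark}
Proposition \ref{bern} also explains the position of the examples of \cite{BBDR}. For the free semigroup the function $\phi$ is minus the logarithm of the weight of the first letter. Since it depends on one coordinate only, the argument of Lemma \ref{block} shows that its Mackey flow is a point or a circle. The other standard flows require dependence on infinitely many coordinates.
\end{remark}

\begin{remark}
The measure $\mu_*$ is not symmetric. Our construction uses homomorphisms of small positive drift, and these do not exist for a symmetric walk. Theorem \ref{nec} applies to symmetric measures, but we do not know whether symmetric finitely supported measures realize every standard flow.
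\end{remark}

\begin{thebibliography}{99}

\bibitem{Am} W. Ambrose, \emph{Representation of ergodic flows}, Ann. of Math. 42 (1941), 723--739.

\bibitem{AB} N. Avraham-Re'em and M. Bj\"orklund, \emph{On stationary actions of locally compact groups and their Radon--Nikodym cocycles}, arXiv:2604.09093.

\bibitem{BBDR} B. V. R. Bhat, P. Bikram, S. De and N. Rakshit, \emph{Poisson boundary on full Fock space}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem{BZ} J. Brieussel and T. Zheng, \emph{Speed of random walks, isoperimetry and compression of finitely generated groups}, Ann. of Math. 193 (2021), 1--105.

\bibitem{Co} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976), 73--115.

\bibitem{DM} E. B. Dynkin and M. B. Malyutov, \emph{Random walk on groups with a finite number of generators}, Soviet Math. Dokl. 2 (1961), 399--402.

\bibitem{Fe} J. Feldman, \emph{New $K$-automorphisms and a problem of Kakutani}, Israel J. Math. 24 (1976), 16--38.

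\bibitem{Ha} U. Haagerup, \emph{Connes' bicentralizer problem and uniqueness of the injective factor of type $III_1$}, Acta Math. 158 (1987), 95--148.

\bibitem{Iz} M. Izumi, \emph{Non-commutative Poisson boundaries}, in: Discrete geometric analysis, Contemp. Math. 347, Amer. Math. Soc., 2004, 69--81.

\bibitem{INO} M. Izumi, S. Neshveyev and R. Okayasu, \emph{The ratio set of the harmonic measure of a random walk on a hyperbolic group}, Israel J. Math. 163 (2008), 285--316.

\bibitem{Kai} V. A. Kaimanovich, \emph{The Poisson formula for groups with hyperbolic properties}, Ann. of Math. 152 (2000), 659--692.

\bibitem{Ka} A. B. Katok, \emph{Monotone equivalence in ergodic theory}, Math. USSR Izv. 11 (1977), 99--146.

\bibitem{Ko} A. V. Kochergin, \emph{On the homology of functions over dynamical systems}, Dokl. Akad. Nauk SSSR 231 (1976), 795--798.

\bibitem{Kr} W. Krieger, \emph{On ergodic flows and the isomorphism of factors}, Math. Ann. 223 (1976), 19--70.

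\bibitem{Le} F. Ledrappier, \emph{Some asymptotic properties of random walks on free groups}, in: Topics in probability and Lie groups: boundary theory, CRM Proc. Lecture Notes 28, Amer. Math. Soc., 2001, 117--152.

\bibitem{ORW} D. S. Ornstein, D. J. Rudolph and B. Weiss, \emph{Equivalence of measure preserving transformations}, Mem. Amer. Math. Soc. 37 (1982), no. 262.

\bibitem{Ra1} M. Ratner, \emph{Horocycle flows are loosely Bernoulli}, Israel J. Math. 31 (1978), 122--132.

\bibitem{Ra2} M. Ratner, \emph{The Cartesian square of the horocycle flow is not loosely Bernoulli}, Israel J. Math. 34 (1979), 72--96.

\end{thebibliography}

\end{document}
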